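\documentclass{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{convention}{Convention}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hyp}{\mathbb{H}^2}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SP}{\mathrm{Sp}}
\newcommand{\Spin}{\mathrm{Spin}}
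\newcommand{\Res}{\mathrm{Res}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\slt}{\mathfrak{sl}_2}
\newcommand{\keyword}[1]{\textbf{#1}}

\title{Jordan Algebras and Thin Surface Subgroups of Nonuniform Lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this article we prove that every irreducible nonuniform lattice in a semisimple Lie group of real rank at least two contains a Zariski dense closed surface group. More precisely, this holds for the arithmetic subgroups of every $\Q$-simple isotropic group, with the single exception of $\SL_2$ over $\Q$.

We regard an isotropic group as a split group with coefficients in Jordan algebras. The hardest groups are those of the form $\SL_2(J)$. There we give one shear coordinate of a Farey polygon the value of a unit of $J$, and close up the resulting surface by an integral reflection. Zariski density is then obtained by bending with rational elements, in a finite cover chosen so that the result is again integral.

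When $J$ is formally real, the surface groups are maximal. As a consequence, $\SP_{2n}(\Z)$ contains Zariski dense maximal surface subgroups for all $n\geq 2$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The modular group is the smallest nonuniform arithmetic group. It is virtually free, so it contains no \keyword{surface group}, by which we mean the fundamental group of a closed orientable surface of genus at least two. In this paper we show that it is the only exception. Every other irreducible nonuniform arithmetic lattice contains a surface group, and even a Zariski dense one.

To see what the modular group lacks, consider the ideal polygon with vertices $\infty,0,1,\dots,N$. It is a union of $N$ Farey triangles, and each of its sides is reversed by a half-turn in $\PSL_2(\Z)$. The product of these half-turns is the parabolic element $z\mapsto z+3N$. Now shear along the side $(\infty,0)$, replacing its half-turn $z\mapsto-1/z$ by $z\mapsto-\eta/z$. The product becomes
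\[
A(z)=\eta^{-1}z+3N.
\]
For positive $\eta\neq1$ the cusp opens into a closed geodesic. We obtain a cocompact group by adding the reflection in the axis of $A$, which acts on the real line by
\[
r(z)=\frac{6N\eta}{\eta-1}-z .
\]
All these transformations are integral as soon as $\eta$ is a unit and $\eta-1$ divides $N$. Since $N$ is at our disposal, the only thing missing over $\Z$ is a positive unit other than $1$.

Greenberg, Kaufman, Niemeyer and Wienhard \cite{GKNW} advocate treating a semisimple group as a split group whose building blocks are the groups $\SL_2(J)$ of Jordan algebras $J$. They show that the coordinates attached to a triangulated surface can be evaluated in $J$ and its structure group, and that positivity appears when $J$ is formally real. We apply this point of view over $\Q$, where it leads to the following alternative.
\begin{enumerate}
\item If the rational root system is larger than $A_1$, there is enough room for a cocompact arithmetic Fuchsian group.
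\item If it is $A_1$, the group is $\SL_2(J)$. Unless $J=\Q$, the Jordan algebra supplies either the missing unit or a quadratic field, and the latter again yields an arithmetic Fuchsian group.
\end{enumerate}
A group defined over a larger number field $K$ is handled through the block $\SL_2(K)$. We now describe the results in more detail.

\subsection{Thin surface subgroups}

A subgroup of a lattice is \keyword{thin} if it is Zariski dense and of infinite index \cite{Sar}. It is a well known problem to decide which lattices contain thin surface groups.

For uniform lattices, surface subgroups were constructed by dynamical methods by Kahn--Markovi\'c \cite{KM}, Hamenst\"adt \cite{Ham} and Kahn--Labourie--Mozes \cite{KLM}. Kahn--Wright \cite{KW} extended these methods to nonuniform lattices in $\PSL_2(\C)$. For nonuniform lattices of higher rank, the problem has been studied one family at a time. Thin surface groups were found in $\SL_3(\Z)$ by Long--Reid--Thistlethwaite \cite{LRT}, and in $\SL_4(\Z)$ and $\SL_{2k+1}(\Z)$ by Long--Thistlethwaite \cite{LT1,LT2}. Audibert treated families of lattices in the split groups of types $A$, $B$, $C$ and $G_2$ \cite{Aud1}, and all lattices in $\SP_{2n}(\R)$ other than those commensurable with $\SP_{4k+2}(\Z)$ \cite{Aud2}. The groups $\SL_n(\Z)$ were settled for all $n\geq3$ by Audibert--Douba--Lee--Marquis \cite{ADLM}, using reflection groups. To our knowledge the general nonuniform case has remained open. We give a complete answer.

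\begin{theorem}\label{thm:main}
Let $\bG$ be a connected, almost $\Q$-simple, $\Q$-isotropic algebraic group, and let $\Gamma\subset\bG(\Q)$ be an arithmetic subgroup. Then $\Gamma$ contains a Zariski dense surface group if and only if $\bG$ is not isogenous to $\SL_2$.
\end{theorem}

\begin{corollary}\label{cor:lattices}
Let $G$ be a connected semisimple linear Lie group without compact factors, of real rank at least two. Every irreducible nonuniform lattice in $G$ contains a thin surface group.
\end{corollary}

The subgroups we construct are Anosov in a suitable linear representation, so they are quasi-isometrically embedded. For several types of Lie groups the method also reaches the uniform lattices.

\begin{theorem}\label{thm:uniform}
Let $G$ be a connected noncompact linear Lie group whose complexified Lie algebra is simple of type $B_n$ or $C_n$ with $n\geq2$, or of type $E_7$, $E_8$, $F_4$ or $G_2$. Every arithmetic lattice in $G$ contains a thin surface group.
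\end{theorem}

We do not treat the remaining uniform lattices.

\subsection{Positivity}

Our Zariski dense groups are deformations of explicit ones, so we can keep track of the component of the representation variety in which they lie.

\begin{theorem}\label{thm:positive}\leavevmode
\begin{enumerate}
\item Let $J\neq\Q$ be a finite dimensional simple Jordan algebra over $\Q$ such that $J\otimes\R$ is formally real. Every arithmetic subgroup of $\SL_2(J)$ contains a Zariski dense maximal surface group. In particular this holds for $\SP_{2n}(\Z)$ for all $n\geq2$.
\item Let $\bG$ be split over $\Q$, of type $F_4$, $E_6$ or $E_8$. Every arithmetic subgroup of $\bG$ contains a Zariski dense Hitchin surface group.
\end{enumerate}
\end{theorem}

The first part covers the groups $\SP_{4k+2}(\Z)$, $k\geq 1$, which were excluded in \cite{Aud2}. It also covers the Hilbert modular groups of all totally real fields other than $\Q$. We do not decide whether $\SL_{2k}(\Z)$ contains Hitchin surface groups for all $k\geq 2$.

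\subsection{Rational bending}

Bending, in the form given by Johnson--Millson \cite{JM}, was used to produce thin groups in \cite{BL,LT2,Aud1,Aud2}. There the bending element belongs to the lattice. It is therefore large, and faithfulness is deduced from convexity or positivity. Audibert--Zshornack \cite{AZ} bend by rational elements and obtain rational representations.

We bend by small rational elements, which preserves the Anosov property in any group. We then recover integrality by bending along only a few lifts of the curve in a deep finite cover. Geometrically, this glues pieces of several surfaces along a common closed geodesic, in the spirit of the virtual combination theorem of Baker--Cooper \cite{BC}.

\subsection{Structure of the paper}

Part \ref{part:bending} deals with bending. In Section \ref{sec:dominated} we prove a stability statement which is uniform over all finite covers. In Section \ref{sec:flexible} we introduce flexible surface groups and deform them into Zariski dense ones.

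Part \ref{part:construction} constructs flexible surface groups. Section \ref{sec:SL2} treats the blocks $\SL_2(K)$, and Section \ref{sec:gradings} passes to general isotropic groups.

In Part \ref{part:applications} we deduce the results stated above. Section \ref{sec:thin} concerns thin subgroups and Section \ref{sec:positivity} concerns positivity.

\part{Bending in Arithmetic Groups}\label{part:bending}

\section{Dominated surface groups}\label{sec:dominated}

\begin{convention}
Every surface group $\Delta$ is equipped with an auxiliary hyperbolic structure, so that it acts freely and cocompactly on $\Hyp$. We fix a base point $o\in\Hyp$. The singular values of a linear map between Euclidean spaces are denoted by $\sigma_1\geq\sigma_2\geq\cdots$.
\end{convention}

\subsection{Preliminaries}

\begin{definition}
Let $G$ be a Lie group and $V$ a finite dimensional real representation of $G$. A homomorphism $\rho:\Delta\to G$ is \keyword{dominated} in $V$ if there are $c,\kappa>0$ such that, on $V$,
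\[
\frac{\sigma_1(\rho(g))}{\sigma_2(\rho(g))}\geq c\,e^{\kappa\, d(o,go)}\qquad\text{for all }g\in\Delta .
\]
A surface subgroup of $G$ is dominated if its inclusion is dominated in some $V$.
\end{definition}

The condition does not depend on the norm on $V$. A dominated homomorphism has finite kernel, so it is injective.

Choose a continuous family of Euclidean norms $\|\cdot\|_x$ on $V$, for $x\in\Hyp$, with $\|\rho(g)v\|_{gx}=\|v\|_x$. For a unit tangent vector $\xi$ we write $\xi(t)$ for the corresponding geodesic. Domination is equivalent to the Anosov property, and we need the following direction.

\begin{theorem}[{\cite[Section 4]{BPS}, see also \cite{KLP}}]\label{thm:BPS}
Let $\rho$ be dominated in $V$. There is a continuous equivariant family of splittings $V=L_\xi\oplus W_\xi$, $\xi\in T^1\Hyp$, which is constant along geodesics and has $\dim L_\xi=1$. Moreover there are $C,\kappa>0$ such that
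\[
\frac{\|w\|_{\xi(t)}}{\|w\|_{\xi(0)}}\leq Ce^{-\kappa t}\,\frac{\|v\|_{\xi(t)}}{\|v\|_{\xi(0)}}
\]
for all $t\geq0$ and all nonzero $v\in L_\xi$, $w\in W_\xi$.
\end{theorem}

All our initial examples come from the next lemma. We count Fuchsian representations among the quasi-Fuchsian ones.

\begin{lemma}\label{lem:products}
Let $G$ be the group of real points of a connected semisimple real algebraic group. Let $\psi:\prod_{i=1}^d\SL_2(k_i)\to G$ be a nontrivial homomorphism, where $k_i\in\{\R,\C\}$. Let $h_i\in\mathrm{Lie}(G)$ be the image of $\mathrm{diag}(1,-1)$ in the $i$-th factor, and let $\mathfrak u$ be the sum of the positive eigenspaces of $\mathrm{ad}(h_1+\dots+h_d)$. Assume that each $\mathrm{ad}(h_i)$ has nonnegative eigenvalues on $\mathfrak u$, which is automatic for $d=1$.

If $\rho_i:\Delta\to\SL_2(k_i)$ are quasi-Fuchsian, then $\psi\circ(\rho_1,\dots,\rho_d)$ is dominated.
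\end{lemma}

\begin{proof}
Let $V\subset\bigwedge^{\dim\mathfrak u}\mathrm{Lie}(G)$ be the subrepresentation generated by the line $\bigwedge^{\dim\mathfrak u}\mathfrak u$. This line is preserved by the parabolic subalgebra with nilradical $\mathfrak u$. Hence $V$ is obtained from it by repeatedly applying the opposite nilradical.

Let $h=\sum\ell_ih_i$ with all $\ell_i\geq0$. On a joint eigenspace in $\mathfrak u$, the $h_i$ act by nonnegative integers which are not all zero. So the eigenvalues of $h$ on $\mathfrak u$ are at least $\min\ell_i$. It follows that the two largest eigenvalues of $h$ on $V$ differ by at least $\min\ell_i$.

Choose a norm on $V$ for which the standard maximal compact subgroup of $\prod\SL_2(k_i)$ acts orthogonally and the $h_i$ are symmetric. By the Cartan decomposition, the image of $g\in\Delta$ satisfies $\sigma_1/\sigma_2\geq\min_i\|\rho_i(g)\|$. The right side grows exponentially in $d(o,go)$, since the $\rho_i$ are quasi-Fuchsian.
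\end{proof}

\subsection{Partial bending}

Let $\Delta\subset G$ be a surface group. Let $\gamma\in\Delta$ be a primitive element representing a simple closed geodesic, and let $\ell\subset\Hyp$ be its axis. The translates $g\ell$, $g\in\Delta$, are called \keyword{leaves}. Distinct leaves are disjoint, and their distance is bounded below. We co-orient the leaves invariantly and assume that $o$ lies on none of them. Let $Z$ be the centralizer of $\gamma$ in $G$.

\begin{definition}
Let $\Omega$ be a neighbourhood of $1$ in $Z$, and let $\Delta'\subset\Delta$ have finite index. An \keyword{$\Omega$-small bending datum} for $\Delta'$ assigns an element $B_\lambda\in G$ to each leaf $\lambda$, such that
\begin{enumerate}
\item $B_{g\lambda}=gB_\lambda g^{-1}$ for all $g\in\Delta'$,
\item $g^{-1}B_{g\ell}\,g\in\Omega$ for all $g\in\Delta$.
\end{enumerate}
\end{definition}

Let $x,y$ be points off the leaves. Suppose that the segment from $x$ to $y$ crosses $\lambda_1,\dots,\lambda_m$ in this order, with signs $\varepsilon_1,\dots,\varepsilon_m$. Set
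\[
B(x,y)=B_{\lambda_1}^{\varepsilon_1}\cdots B_{\lambda_m}^{\varepsilon_m}.
\]
The graph dual to the leaves is a tree, so $B(x,y)B(y,z)=B(x,z)$. Together with (1), this shows that
\[
\rho_B(g)=B(o,go)\,g
\]
defines a homomorphism $\Delta'\to G$. In the next statement it is essential that $\Omega$ does not depend on $\Delta'$.

\begin{proposition}\label{prop:stability}
Suppose that $\Delta$ is dominated in $V$. There is a neighbourhood $\Omega$ of $1$ in $Z$ such that $\rho_B$ is dominated in $V$, for every finite index subgroup $\Delta'$ and every $\Omega$-small bending datum $B$ for $\Delta'$.
\end{proposition}

\begin{proof}
Take the splitting of Theorem \ref{thm:BPS}. Let $|\cdot|_\xi$ be the Euclidean norm which agrees with $\|\cdot\|_{\xi(0)}$ on $L_\xi$ and on $W_\xi$ and makes them orthogonal. By cocompactness the two norms are uniformly equivalent. Write $V_\xi=(V,|\cdot|_\xi)$, and consider the cone
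\[
\mathcal C_\xi=\{v+w\mid v\in L_\xi,\ w\in W_\xi,\ |w|_\xi\leq|v|_\xi\}.
\]

Choose $T$ with $Ce^{-\kappa T}\leq1/4$. Let $\xi'$ be obtained from $\xi$ by flowing for a time in $[T,3T]$. The identity map $I:V_\xi\to V_{\xi'}$ multiplies lengths in $L_\xi$ by some number $a$, and it has norm at most $a/4$ on $W_\xi$. In particular $\|\wedge^2I\|\leq a^2/4$. The numbers $a$ stay in a compact subset of $(0,\infty)$. Hence there is $\delta>0$, independent of $\xi$ and $\xi'$, such that every linear map $I':V_\xi\to V_{\xi'}$ with $\|I'-I\|<\delta$ has the following properties:
\begin{enumerate}
\item[(a)] $I'(\mathcal C_\xi)\subset\mathcal C_{\xi'}$,
\item[(b)] $I'$ multiplies the length of the $L$-component of each vector in $\mathcal C_\xi$ by at least $9a/10$,
\item[(c)] $\|\wedge^2I'\|\leq a^2/3$.
\end{enumerate}

Let $y$ be a point on a leaf $\lambda$. We can write $\lambda=g\ell$ with $g^{-1}y$ in a fixed compact segment of $\ell$. By condition (2), the operators $B_\lambda^{\pm1}$ are uniformly close to the identity for the norm $\|\cdot\|_y$ when $\Omega$ is small. A segment of length at most $3T$ crosses a bounded number of leaves, and the norms along it are uniformly equivalent. So we can choose $\Omega$, without reference to $\Delta'$, such that $B(\xi'(0),\xi(0)):V_\xi\to V_{\xi'}$ is within $\delta$ of $I$ whenever it is defined.

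Now let $g\in\Delta'$ with $d(o,go)>2T$. Divide the geodesic from $go$ to $o$ into $n$ segments with lengths in $[T,3T]$ and endpoints off the leaves. Let $\xi_0,\dots,\xi_n$ be the tangent vectors at these endpoints, and let $a_1,\dots,a_n$ be the corresponding numbers $a$. The map $P=B(o,go):V_{\xi_0}\to V_{\xi_n}$ is a composition of $n$ maps satisfying (a)--(c). Therefore
\[
\sigma_1(P)\geq\prod_j\frac{9a_j}{10},\qquad
\sigma_1(P)\sigma_2(P)\leq\prod_j\frac{a_j^2}{3},\qquad\text{and so}\qquad
\frac{\sigma_1(P)}{\sigma_2(P)}\geq2^n .
\]
The map $g$ is an isometry from $\|\cdot\|_o$ to $\|\cdot\|_{go}$. Thus the singular values of $\rho_B(g)=Pg$ for $\|\cdot\|_o$ agree with those of $P$ up to a uniform factor. Since $n\geq d(o,go)/3T$, this proves the proposition.
\end{proof}

\section{Flexible surface groups}\label{sec:flexible}

In this section $\bG$ is a connected almost $\Q$-simple group with Lie algebra $\g$. It may be anisotropic.

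\begin{definition}
Let $\bS$ be a $\Q$-group which over $\C$ is a product of copies of $\SL_2$. A $\Q$-homomorphism $\varphi:\bS\to\bG$ is \keyword{even} if it is nontrivial and the center of $\bS(\C)$ acts trivially on $\g\otimes\C$.
\end{definition}

If $\varphi$ is even, every irreducible $\bS(\C)$-submodule of $\g\otimes\C$ has a nonzero vector of weight zero. Consequently, for each semisimple $\gamma\in\varphi(\bS)$, the fixed space $\g^\gamma$ generates $\g$ as a module over $\varphi(\bS)$.

\begin{definition}\label{def:flexible}
A surface group $\Delta\subset\bG(\Q)$ is \keyword{flexible} if
\begin{enumerate}
\item a finite index subgroup of $\Delta$ lies in an arithmetic subgroup of $\bG$,
\item $\Delta$ is dominated as a subgroup of $\bG(\R)$,
\item the identity component of its Zariski closure is semisimple,
\item $\Delta\cap\varphi(\bS)$ is Zariski dense in $\varphi(\bS)$ for some even $\varphi:\bS\to\bG$.
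\end{enumerate}
\end{definition}

All four conditions pass to subgroups of finite index.

\begin{theorem}\label{thm:bending}
Let $\Delta\subset\bG(\Q)$ be flexible and let $\Gamma\subset\bG(\Q)$ be arithmetic. There are a finite index subgroup $\Delta'\subset\Delta$ and a dominated homomorphism $\rho:\Delta'\to\Gamma$ whose image is Zariski dense in $\bG$. It is joined to the inclusion by a path in $\mathrm{Hom}(\Delta',\bG(\R))$.
\end{theorem}

\begin{proof}
\textbf{Step 1: The curve.} After passing to a finite index subgroup, the Zariski closure $\bH$ of $\Delta$ is connected and semisimple. By (4) we can choose a nontrivial semisimple element $\gamma\in\Delta\cap\varphi(\bS)$. Then $\g^\gamma$ generates $\g$ as an $\bH$-module.

By Scott's theorem \cite{Sco}, there is a finite index subgroup containing $\gamma$ in which $\gamma$ is primitive and represents a simple closed geodesic. A separating geodesic has a nonseparating lift in a suitable double cover. So we may assume that $\gamma$ is simple and nonseparating in $\Delta\backslash\Hyp$. Let $\ell$ be its axis, and fix $\Omega$ as in Proposition \ref{prop:stability}.

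\medskip\noindent\textbf{Step 2: The bending elements.} Let $\bZ$ be the identity component of the centralizer of $\gamma$ in $\bG$. Its Lie algebra is $\g^\gamma$. Choose a connected open neighbourhood $\Omega_1$ of $1$ in $\bZ(\R)$ with $\Omega_1^{-1}\Omega_1\subset\Omega$. The rational points of a connected linear algebraic group are dense in its real points \cite[Theorem 7.7]{PR}. Hence $\Omega_1\cap\bZ(\Q)$ is Zariski dense in $\bZ$.

Let $\mathbf N$ be the connected $\Q$-group generated by the groups $b\bH b^{-1}$ for $b\in\Omega_1\cap\bZ(\Q)$. By density it is generated by all $\bZ$-conjugates of $\bH$, so it is normalized by $\bZ$. The Lie algebra of its normalizer is thus an $\bH$-module containing $\g^\gamma$, and so it is $\g$. Since $\bG$ is almost $\Q$-simple, we get $\mathbf N=\bG$. For reasons of dimension, finitely many conjugates suffice. Choose
\[
b_0=1,\ b_1,\ \dots,\ b_{k-1}\in\Omega_1\cap\bZ(\Q)
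\]
such that the groups $b_i\bH b_i^{-1}$ generate $\bG$. We read the indices modulo $k$.

\medskip\noindent\textbf{Step 3: The cover.} Elements of $\bG(\Q)$ commensurate $\Gamma$. Therefore
\[
\Delta_1=\Delta\cap\bigcap_ib_i^{-1}\Gamma b_i
\]
has finite index in $\Delta$. The image $c$ of $\ell$ in $\Delta_1\backslash\Hyp$ is a simple closed geodesic. It is nonseparating, because its homology class maps to a nonzero multiple of the class of $\gamma$. Let $\nu:\Delta_1\to\Z$ be the intersection number with $c$.

Let $R$ be the component of $\Hyp\setminus\Delta_1\ell$ which is adjacent to $\ell$ on the negative side, and let $F\subset\Delta_1$ be its stabilizer. Choose $t\in\Delta_1$ such that $tR$ is the component adjacent to $\ell$ on the positive side. Then $\nu(t)=1$, and $\ker\nu$ is generated by the groups $t^jFt^{-j}$, $j\in\Z$.

We may assume that $F$ is Zariski dense in $\bH$. Indeed, $\ker\nu$ contains the commutator subgroup of $\Delta_1$, so it is dense in the semisimple group $\bH$. In characteristic zero, a dense subgroup of a connected semisimple group has a finitely generated dense subgroup. After conjugating by a power of $t$, we find $m$ such that the groups $t^{-j}Ft^j$ with $0\leq j<m$ generate a dense subgroup. Replace $\Delta_1$ by $\nu^{-1}(m\Z)$ and redefine $c,\nu,R,F,t$ accordingly. The new $F$ contains all these groups.

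\medskip\noindent\textbf{Step 4: Integrality.} Put $\Delta'=\nu^{-1}(k\Z)$. For $g\in\Delta_1$ define
\[
B_{g\ell}=g\,b_i^{-1}b_{i+1}\,g^{-1},\qquad i=\nu(g),
\]
and set $B_\lambda=1$ on all other leaves. This is well defined, since the stabilizer of $\ell$ in $\Delta_1$ lies in $\ker\nu$ and commutes with the $b_i$. It is an $\Omega$-small bending datum for $\Delta'$. So $\rho=\rho_B$ is dominated. Moving $b_1,\dots,b_{k-1}$ to $1$ inside $\Omega_1$ joins $\rho$ to the inclusion.

Take the base point $o$ in $R$, and put $t_i=b_itb_i^{-1}\in\Gamma$. The regions $t^iR$ and $t^{i+1}R$ are separated by $t^i\ell$. Induction on $i$ gives
\[
B(o,t^io)=t_1\cdots t_i\,b_i\,t^{-i}.
\]
If $g\in\Delta'$ stabilizes $t^iR$, the cocycle identity gives $\rho(g)=B(o,t^io)\,g\,B(o,t^io)^{-1}$. Hence, for $f\in F$ and $0\leq i<k$,
\begin{equation}\label{eq:generators}
\rho(t^ift^{-i})=(t_1\cdots t_i)\,(b_ifb_i^{-1})\,(t_1\cdots t_i)^{-1},\qquad
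\rho(t^k)=t_1\cdots t_k .
\end{equation}
The elements $t^ift^{-i}$ and $t^k$ generate $\Delta'$. The right hand sides lie in $\Gamma$, because $b_i\Delta_1b_i^{-1}\subset\Gamma$ for all $i$. Thus $\rho(\Delta')\subset\Gamma$.

\medskip\noindent\textbf{Step 5: Density.} Let $\bG'$ be the Zariski closure of $\rho(\Delta')$. We show by induction on $i<k$ that $b_i\bH b_i^{-1}\subset\bG'$. For $i=0$ this is the density of $F$. If it holds for all smaller indices, then $t_1,\dots,t_{i-1}\in\bG'$. By \eqref{eq:generators}, the group $\bG'$ then contains $t_i(b_i\bH b_i^{-1})t_i^{-1}$. This equals $b_i\bH b_i^{-1}$, since $t_i$ belongs to that group. By Step 2 we conclude that $\bG'=\bG$.
\end{proof}

Arithmetic Fuchsian groups provide the first examples of flexible groups.

\begin{lemma}\label{lem:fuchsian}
Let $k$ be a totally real field, and let $B$ be a quaternion division algebra over $k$ which is split at exactly one real place. If there is an even homomorphism $\varphi$ from $\bS=\Res_{k/\Q}\SL_1(B)$ to $\bG$, then $\bG(\Q)$ contains a flexible surface group.
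\end{lemma}

\begin{proof}
A torsion free arithmetic subgroup of $\bS$ is a cocompact Fuchsian group, and it is Zariski dense in $\bS$. Let $\Delta$ be its image. The group $\bS(\R)$ is the product of $\SL_2(\R)$ and a compact group, and $\varphi$ has finite kernel. The compact factor changes singular values by bounded factors only. So $\Delta$ is dominated by Lemma \ref{lem:products} with $d=1$. The other conditions of Definition \ref{def:flexible} are immediate.
\end{proof}

\part{Surface Groups over Jordan Algebras}\label{part:construction}

\section{The blocks \texorpdfstring{$\SL_2(K)$}{SL2(K)}}\label{sec:SL2}

We construct quasi-Fuchsian surface groups in $\SL_2(\Oo_K)$ for every number field $K\neq\Q$. There are three cases.

\subsection{Shearing by a unit}

\begin{proposition}\label{prop:shear}
Let $L\neq\Q$ be a number field with a real embedding. There is a surface group $\Delta\subset\SL_2(\Oo_L)$ such that
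\begin{enumerate}
\item $\Delta\cap\SL_2(\Z)$ is nonelementary,
\item every real embedding of $L$ maps $\Delta$ to a cocompact Fuchsian group,
\item all these Fuchsian representations induce the same orientation.
\end{enumerate}
\end{proposition}

\begin{proof}
By Dirichlet's theorem, $L$ has a unit of infinite order. Let $\eta$ be its square, and choose an integer $N\geq2$ divisible by $\eta-1$ in $\Oo_L$. Consider the following elements of $\PGL_2(\Oo_L)$, where $0\leq j<N$:
\[
s_*(z)=-\frac{\eta}{z},\qquad
s_j(z)=j+\frac{(z-j)-1}{2(z-j)-1},\qquad
s_N(z)=N-\frac1{z-N}.
\]
The elements $s_0,\dots,s_N$ lie in $\PSL_2(\Z)$. For $j<N$ we have $s_j(j-1/u)=j+1-1/(u+2)$. By induction,
\[
s_{j-1}\cdots s_0s_*(z)=j-\frac{1}{\eta^{-1}z+2j}\qquad(0\leq j\leq N).
\]
Therefore $A=s_Ns_{N-1}\cdots s_0s_*$ is given by $A(z)=\eta^{-1}z+3N$. Its fixed points are $\infty$ and
\[
z_0=\frac{3N\eta}{\eta-1}\in\Oo_L .
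\]
So $r(z)=2z_0-z$ lies in $\PGL_2(\Oo_L)$ as well. Let $W_0$ be the group generated by $s_*,s_0,\dots,s_N$, and let $W$ be generated by $W_0$ and $r$.

Fix a real embedding of $L$ and identify $\PGL_2(\R)$ with the full isometry group of $\Hyp$. We have $\eta>0$ and $\eta\neq1$. The generators of $W_0$ are half-turns about points on the $N+2$ sides of the ideal polygon $\Pi$ with vertices $\infty,0,\dots,N$. The $W_0$-translates of $\Pi$ therefore tile a convex set $C$. The quotient $W_0\backslash C$ is an open disc with $N+2$ cone points, and the holonomy of its end is $A$.

The element $A$ is hyperbolic. In this situation the metric completion of a surface glued from ideal polygons adds a closed geodesic at the end \cite[Section 3.4]{Thu}. Thus $W_0$ acts cocompactly on $\overline C$, and the boundary of $\overline C$ consists of the translates of the axis of $A$. The reflections in these disjoint lines generate a discrete group with fundamental domain $\overline C$. They are the $W_0$-conjugates of $r$. Hence $W$ is the semidirect product of this reflection group with $W_0$, and it is discrete and cocompact.

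Let $\Delta$ consist of the elements of $\SL_2(\Oo_L)$ which are congruent to $1$ modulo $3$ and whose images lie in $W$. It is torsion free and maps isomorphically onto a finite index subgroup of $W$. This proves (2).

The group generated by $s_0,s_1,s_2$ is a free product of three groups of order two, which gives (1). The orientation of a Fuchsian representation is determined by the cyclic order of the attracting fixed points of a nonelementary subgroup. All real embeddings agree on $\Delta\cap\SL_2(\Z)$, so (3) follows.
\end{proof}

\begin{remark}
In the language of \cite{GKNW}, the Farey triangulation is the point at which all coordinates are $1$. The number $3N$ is the total potential at the puncture, and $\eta$ acts through the structure group of the Jordan algebra. Our calculation takes place in a commutative algebra, so it needs only the classical shear coordinates \cite{Thu,FG}.
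\end{remark}

\begin{example}
Let $L$ be a totally real cubic field. A quaternion division algebra over $\Q$ cannot split over $L$, so $\SL_2(\Oo_L)$ contains no cocompact arithmetic Fuchsian group. For $L=\Q(\theta)$ with $\theta=2\cos(2\pi/7)$, both $\eta=\theta^2$ and $\eta-1$ are units, and we may take $N=2$.
\end{example}

\subsection{Fields without real subfields}

\begin{proposition}\label{prop:complex}
Let $K\subset\C$ be a totally complex number field of degree at least $4$ with $K\cap\R=\Q$. There is a quasi-Fuchsian surface group $\Delta\subset\SL_2(\Oo_K)$ such that $\Delta\cap\SL_2(\Z)$ is nonelementary.
\end{proposition}

\begin{proof}
Take high powers of two hyperbolic elements of $\SL_2(\Z)$ whose axes cross. They generate a free group $F$ whose convex core is a torus with one geodesic boundary component. Let $A$ be their commutator. Its eigenvalues are real quadratic irrationals, so they generate a quadratic extension $E\subset\C$ of $K$.

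Let $U$ be the centralizer of $A$ in $\SL_2(\Oo_K)$. For $b\in U$, let $u(b)$ be the eigenvalue of $b$ on a fixed eigenline of $A$. This identifies $U$ with a finite index subgroup of the group of units of $E$ of relative norm one. By Dirichlet's theorem, $U$ has rank $[K:\Q]/2\geq2$.

If $u(b)$ is real, then $u(b)+u(b)^{-1}\in K\cap\R=\Q$. So $u(b)$ lies in one of the finitely many quadratic subfields of $E$. An abelian group of rank at least two is not a finite union of subgroups of rank at most one. Hence the elements with real eigenvalues form a subgroup of infinite index in $U$. It follows that the arguments of the numbers $u(b)$ are dense in the circle.

Choose $b_j\in U$ with $\arg u(b_j)\to\pi/2$. After multiplying by even powers of $A$ and passing to a subsequence, $b_j$ converges to some $b_\infty\in\SL_2(\C)$. In a real coordinate in which $A$ fixes $0$ and $\infty$, we have $b_\infty(z)=-cz$ with $c>0$. Thus $b_\infty$ preserves the hyperbolic plane spanned by the real line, and it exchanges the two sides of the axis of $A$.

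For $b$ commuting with $A$, let $\rho_b$ be the representation of the genus two group $F*_{\langle A\rangle}F$ which is the inclusion on the first factor and conjugation by $b$ on the second. Then $\rho_{b_\infty}$ is the holonomy of the double of the convex core, glued with a twist. So it is Fuchsian. Quasi-Fuchsian representations form an open set, and we let $\Delta$ be the image of $\rho_{b_j}$ for large $j$.
\end{proof}

\subsection{Quadratic fields}

\begin{lemma}\label{lem:quadratic}
Let $L$ be a quadratic field, and let $\psi:\Res_{L/\Q}\SL_2\to\bG$ be a $\Q$-homomorphism whose restriction to $\SL_2$ is even. Then $\bG(\Q)$ contains a flexible surface group.
\end{lemma}

\begin{proof}
Let $B$ be the quaternion algebra over $\Q$ ramified exactly at two primes which are inert in $L$. It is an indefinite division algebra split by $L$. This gives an embedding $\SL_1(B)\to\Res_{L/\Q}\SL_2$, which over $\C$ is conjugate to the diagonal one. Its composition with $\psi$ is even, so Lemma \ref{lem:fuchsian} applies.
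\end{proof}

\begin{remark}\label{rem:conditions}
Let $K$ be a number field, and let $\Delta\subset\SL_2(\Oo_K)$ be a surface group for which $\Delta\cap\SL_2(\Z)$ is nonelementary. The Zariski closure of $\Delta$ in $\Res_{K/\Q}\SL_2$ contains the diagonal $\SL_2$. So its identity component maps onto each simple factor over $\C$, and therefore has trivial radical.

Now let $\psi:\Res_{K/\Q}\SL_2\to\bG$ have even restriction to $\SL_2$. Then $\psi(\Delta)$ satisfies conditions (1), (3) and (4) of Definition \ref{def:flexible}. Thus it is a flexible surface group as soon as $\psi|_\Delta$ is dominated.
\end{remark}

\section{Root gradings of isotropic groups}\label{sec:gradings}

Let $G$ be an absolutely almost simple, simply connected, isotropic group over a number field $K$, and put $\bG=\Res_{K/\Q}G$. The goal of this section is the following result.

\begin{theorem}\label{thm:existence}
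Unless $K=\Q$ and $G=\SL_2$, the group $\bG(\Q)$ contains a flexible surface group.
\end{theorem}

\subsection{The split subgroup}

We recall a standard construction, compare \cite{BT} and \cite[Section 3]{GKNW}. Let $\mathfrak a$ be the Lie algebra of a maximal $K$-split torus. Let $\Phi$ be the corresponding root system, which may be nonreduced, and write $\g=\g_0\oplus\bigoplus_{\alpha\in\Phi}\g_\alpha$.

\begin{lemma}\label{lem:split}\leavevmode
\begin{enumerate}
\item Every nonzero $X\in\g_\alpha$ belongs to an $\slt$-triple $(X,\check\alpha,Y)$ with $Y\in\g_{-\alpha}$.
\item There is a split simple subalgebra of $\g$ with Cartan subalgebra $\mathfrak a$ and with the same simple roots as $\Phi$.
\item There is a nontrivial $K$-homomorphism $\SL_2\to G$ for which $-1$ acts trivially on $\g$.
\end{enumerate}
\end{lemma}

\begin{proof}
The graded Jacobson--Morozov theorem gives a triple $(X,h,Y)$ with $h\in\g_0$ and $Y\in\g_{-\alpha}$. The element $h$ is tangent to a split torus commuting with $\mathfrak a$, so $h\in\mathfrak a$. Since $h=[X,Y]$, it is orthogonal to $\ker\alpha$ for the Killing form. As $\alpha(h)=2$, we get $h=\check\alpha$.

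Choose such a triple $(X_\alpha,\check\alpha,Y_\alpha)$ for each simple root. For $\alpha\neq\beta$ we have $[X_\alpha,Y_\beta]=0$, because $\alpha-\beta$ is not a root. The remaining Serre relations follow since $\g$ is finite dimensional. This proves (2).

For (3), take a principal $\slt$ of this subalgebra. Its semisimple element takes the value $2$ on each simple root, so all its eigenvalues on $\g$ are even.
\end{proof}

\begin{proposition}\label{prop:bigfield}
Theorem \ref{thm:existence} holds if $K\neq\Q$.
\end{proposition}

\begin{proof}
Lemma \ref{lem:split}(3) gives $\psi:\Res_{K/\Q}\SL_2\to\bG$ with even restriction to $\SL_2$. If $K$ is quadratic, we apply Lemma \ref{lem:quadratic}.

Otherwise there is a surface group $\Delta\subset\SL_2(\Oo_K)$ which meets $\SL_2(\Z)$ in a nonelementary group and is quasi-Fuchsian at some archimedean place $v$. Indeed, if $K$ contains a field $L\neq\Q$ with a real embedding, we use Proposition \ref{prop:shear} and extend that embedding to $K$. If it does not, Proposition \ref{prop:complex} applies.

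By Lemma \ref{lem:products} with $d=1$, the homomorphism $\psi|_\Delta$ is dominated in a representation of the factor $G(K_v)$ of $\bG(\R)$. We conclude by Remark \ref{rem:conditions}.
\end{proof}

For the rest of this section $K=\Q$, so that $\bG=G$.

\subsection{Larger gradings}

\begin{lemma}\label{lem:twist}
Let $\varphi_0:\PGL_2\to G$ be a nontrivial $\Q$-homomorphism, and let $B$ be an indefinite quaternion algebra over $\Q$. There is a $\Q$-homomorphism $\PGL_1(B)\to G$ which is $G(\R)$-conjugate to $\varphi_0$ under a suitable real isomorphism $\PGL_1(B)\simeq\PGL_2$.
\end{lemma}

\begin{proof}
The algebra $B$ is given by a Galois cocycle $c$ with values in $\PGL_2$, whose class is trivial over $\R$. Since $G$ is simply connected, the map $H^1(\Q,G)\to H^1(\R,G)$ is injective \cite[Theorem 6.6]{PR}. Thus $\varphi_0(c_\sigma)=g^{-1}\sigma(g)$ for some $g\in G(\overline\Q)$. The homomorphism $g\varphi_0g^{-1}$ is then defined over $\Q$ on the twisted group $\PGL_1(B)$.

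For complex conjugation $\sigma$, write $c_\sigma=m^{-1}\sigma(m)$ with $m\in\PGL_2(\C)$. Then $g\varphi_0(m)^{-1}\in G(\R)$, which gives the last assertion.
\end{proof}

\begin{proposition}\label{prop:larger}
Theorem \ref{thm:existence} holds if $K=\Q$ and $\Phi$ is not of type $A_1$.
\end{proposition}

\begin{proof}
By Lemmas \ref{lem:twist} and \ref{lem:fuchsian}, we are done whenever there is a nontrivial $\Q$-homomorphism $\PGL_2\to G$.

Suppose that $\Phi$ is nonreduced, and let $\alpha$ and $\beta=2\alpha$ be roots. By Lemma \ref{lem:split}(1), each of them gives a homomorphism $\SL_2\to G$. The associated cocharacters satisfy $\check\alpha=2\check\beta$. So $\check\alpha(-1)=1$, and the first homomorphism factors through $\PGL_2$.

Suppose that $\Phi$ is reduced and is not of type $B_2$. Then the split subalgebra of Lemma \ref{lem:split}(2) contains $\mathfrak{sl}_3$. We use the composition $\PGL_2\to\SL_3\to G$, where the first map is the adjoint representation.

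Finally let $\Phi$ be of type $B_2$. Consider the quadratic forms
\[
q=\langle1,1,-3\rangle,\qquad f=q\perp\langle-1,-1\rangle .
\]
The form $q$ is indefinite and anisotropic over $\Q$, while $f$ has Witt index two. So $\Spin(f)$ is split, and Lemma \ref{lem:split}(2) gives a homomorphism $\Spin(f)\to G$. The center of $\Spin(f)$ acts trivially on $\g$, since the nonzero weights of $\g$ are roots. Hence the restriction to $\Spin(q)$ is even. This group is $\SL_1(B)$ for an indefinite quaternion division algebra $B$, and Lemma \ref{lem:fuchsian} applies.
\end{proof}

\subsection{\texorpdfstring{$A_1$}{A1}-gradings}

Let $J$ be a finite dimensional simple Jordan algebra over $\Q$. Following \cite{GKNW}, we write
\[
\slt(J)=J_{-1}\oplus\g_0\oplus J_1
\]
for its Tits--Kantor--Koecher algebra, and $\SL_2(J)$ for the simply connected group with this Lie algebra. This group is almost $\Q$-simple, and it depends only on the isotopy class of $J$.

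Let $L\subset J$ be a subfield containing the identity. The two copies of $L$ in $J_{\pm1}$ generate a perfect central extension of $\slt(L)$. By Whitehead's lemma it is $\slt(L)$ itself. We obtain a homomorphism
\[
\psi_L:\Res_{L/\Q}\SL_2\to\SL_2(J).
\]
Its restriction to $\SL_2$ has weights $0,\pm2$ on $\slt(J)$, so it is even.

\begin{proposition}\label{prop:jordan}
Let $L\subset J$ be a totally real subfield other than $\Q$, and let $\Delta$ be the group of Proposition \ref{prop:shear}. Then $\psi_L(\Delta)$ is flexible.
\end{proposition}

\begin{proof}
Let $e_1,\dots,e_d$ be the primitive idempotents of $L\otimes\R=\R^d$. Over $\R$, the map $\psi_L$ is a homomorphism from $\SL_2(\R)^d$. In the notation of Lemma \ref{lem:products} we have $\mathfrak u=J_1\otimes\R$, and $h_i$ acts on it as twice the Jordan multiplication by $e_i$. By the Peirce decomposition, its eigenvalues lie in $\{0,1,2\}$. All $d$ components of $\Delta$ are Fuchsian, so $\psi_L|_\Delta$ is dominated. Now use Remark \ref{rem:conditions}.
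\end{proof}

\begin{lemma}\label{lem:subfield}
Let $J\neq\Q$ be a finite dimensional central Jordan division algebra over $\Q$. Some isotope of $J$ contains a subfield $L\neq\Q$ which is totally real or quadratic.
\end{lemma}

\begin{proof}
Let $d$ be the degree of $J$. If $d=2$, any element outside $\Q$ generates a quadratic field. So let $d\geq3$.

Over a number field there are no Albert division algebras, and a division algebra with an involution of the first kind has degree at most two. The classification of central simple Jordan algebras \cite{Jac} therefore leaves two possibilities:
\begin{enumerate}
\item[(a)] $J$ is the Jordan algebra of a central division algebra $D$ of degree $d$ over $E=\Q$,
\item[(b)] $J$ consists of the elements fixed by a unitary involution of a central division algebra $D$ of degree $d$ over a quadratic field $E$.
\end{enumerate}

Suppose that $d$ is odd. Then $D$ splits at the archimedean places. So $J\otimes\R$ is either $M_d(\R)$ or an isotope of the algebra of Hermitian complex $d\times d$ matrices. In the second case, after passing to a rational isotope, the involution is positive and $J\otimes\R$ is the Hermitian algebra itself. In both cases the elements with $d$ distinct real eigenvalues form a nonempty open set. A rational element of this set generates a totally real field of degree $d$.

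Suppose that $d$ is even. In case (b), the algebra $D$ can ramify only above places of $\Q$ which split in $E$, since its corestriction is trivial. Choose an imaginary quadratic field $L\neq E$ in which no prime below a ramified place of $D$ splits. Then $LE/E$ has local degree two at each ramified place. All local indices of $D\otimes_ELE$ therefore divide $d/2$, and so $LE$ embeds in $D$. This settles case (a).

In case (b), consider the involution of $LE$ which fixes $L$ and is nontrivial on $E$. It extends to a unitary involution of $D$ \cite[Theorem 4.14]{KMRT}. The fixed elements of the extension form an isotope of $J$ containing $L$.
\end{proof}

\begin{proof}[Proof (of Theorem \ref{thm:existence})]
By Propositions \ref{prop:bigfield} and \ref{prop:larger}, we may assume that $K=\Q$ and $\Phi=\{\pm\alpha\}$. By Lemma \ref{lem:split}(1) the Lie algebra $\g$ is $A_1$-graded. So $\g=\slt(J)$ for a Jordan algebra structure $J$ on $\g_\alpha$, see \cite{Jac} or \cite[Section 3]{GKNW}.

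The same lemma shows that every nonzero element of $J$ is invertible. The algebra $J$ is central because $G$ is absolutely almost simple, and $J\neq\Q$ because $G\neq\SL_2$. Choose $L$ as in Lemma \ref{lem:subfield}. If $L$ is totally real we apply Proposition \ref{prop:jordan}. If it is quadratic we apply Lemma \ref{lem:quadratic} to $\psi_L$.
\end{proof}

\part{Applications}\label{part:applications}

\section{Thin surface subgroups}\label{sec:thin}

An isogeny maps a torsion free arithmetic subgroup isomorphically onto an arithmetic subgroup. In the proofs below we may therefore assume that the algebraic groups are simply connected.

\subsection{Nonuniform lattices}

\begin{proof}[Proof (of Theorem \ref{thm:main})]
Arithmetic subgroups of $\SL_2$ are virtually free, so they contain no surface groups. In all other cases, write $\bG=\Res_{K/\Q}G$ with $G$ absolutely almost simple and $K$-isotropic. Theorem \ref{thm:existence} gives a flexible surface group, and Theorem \ref{thm:bending} turns it into a Zariski dense surface subgroup of $\Gamma$.
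\end{proof}

\begin{proof}[Proof (of Corollary \ref{cor:lattices})]
By Margulis' arithmeticity theorem \cite{Mar} and Godement's compactness criterion, the lattice is, up to isogeny and commensurability, an arithmetic subgroup of an almost $\Q$-simple isotropic group. This group is not $\SL_2$, since its real rank is at least two. So Theorem \ref{thm:main} applies. The lattice contains $\Z^2$, and hence any surface subgroup has infinite index.
\end{proof}

\subsection{Uniform lattices}

The use of a torus split by a quadratic extension in the following proof is classical, see \cite[Chapter 6]{PR}.

\begin{proof}[Proof (of Theorem \ref{thm:uniform})]
The lattice comes from an absolutely almost simple group $G$ over a totally real field $K$, which is noncompact at exactly one real place $v$. Such a lattice is not virtually a surface group, so it suffices to find a Zariski dense surface subgroup. By Theorem \ref{thm:main} we may assume that $G$ is anisotropic.

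We will find a ternary quadratic form $q$ over $K$, indefinite at $v$, and a nontrivial homomorphism $\Spin(q)\to G$ under which the center acts trivially on $\g$. Then $q$ is anisotropic over $K$ and definite at the other real places. So Lemma \ref{lem:fuchsian} and Theorem \ref{thm:bending} finish the proof.

In type $B_n$, which includes $C_2$, we have $G=\Spin(f)$. We take for $q$ a ternary subform of $f$ which is indefinite at $v$.

In the other types, the Dynkin diagram has no automorphisms and the center of $G$ has order at most two. Choose a totally imaginary quadratic extension $E/K$ which kills the Tits class of $G$, and let $\sigma$ be its nontrivial automorphism. Simply connected groups have trivial $H^1$ over $E$ \cite[Theorem 6.6]{PR}, so $G$ splits over $E$.

A generic Borel subgroup $P$ defined over $E$ is opposite to $\sigma(P)$. Then $T=P\cap\sigma(P)$ is a maximal $K$-torus split by $E$. The action of $\sigma$ on the roots of $T$ exchanges positive and negative roots. As there are no diagram automorphisms, this action is $-1$.

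In particular $T(K_v)$ is compact. The division of the roots into compact and noncompact ones is given by a homomorphism from the root lattice to $\{\pm1\}$. It is nontrivial since $G(K_v)$ is noncompact. Now consider the roots which lie in a closed subsystem of type $A_2$. These are all roots in types $E_7$, $E_8$ and $F_4$, the short roots in type $C_n$ with $n\geq3$, and the long roots in type $G_2$. In each case they generate a sublattice of odd index. So one of these subsystems contains a noncompact root.

This subsystem is stable under $\sigma$. It defines a $K$-subgroup of outer type $A_2$ which splits over $E$. The simply connected cover of that subgroup is $\SU(h)$ for a ternary Hermitian form $h$ over $E/K$, and $h$ is indefinite at $v$. Diagonalize $h$, and let $q$ be the quadratic form with the same coefficients. The composition $\Spin(q)\to\SO(q)\to\SU(h)\to G$ is as required.
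\end{proof}

\section{Positivity}\label{sec:positivity}

Maximal representations are those whose Toledo invariant is as large as possible \cite{BIW}. Hitchin representations are the deformations of a Fuchsian representation composed with a principal homomorphism \cite{Hit}. Both classes are unions of components of the representation variety, and both are stable under restriction to finite index subgroups. By the last assertion of Theorem \ref{thm:bending}, it is therefore enough to find a flexible group in the required class.

\begin{proof}[Proof (of Theorem \ref{thm:positive})]
(1) Every subfield of $J$ is totally real. We claim that there is a subfield $L\neq\Q$ containing the identity. If the center of $J$ is larger than $\Q$, we take the center. Otherwise $J$ is central simple of degree at least two, and its generic minimal polynomial is irreducible \cite{Jac}. By Hilbert's irreducibility theorem, some element of $J$ generates a field of that degree.

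By Proposition \ref{prop:jordan}, the group $\psi_L(\Delta)$ is flexible. The real group $\SL_2(J\otimes\R)$ is Hermitian of tube type. Refine the idempotents $e_1,\dots,e_d$ of $L\otimes\R$ to a Jordan frame of $J\otimes\R$. The frame defines a maximal polydisc. The $i$-th factor of $\SL_2(\R)^d$ acts diagonally on the $\mathrm{rk}(e_i)$ discs belonging to $e_i$.

By Proposition \ref{prop:shear}, all components of $\Delta$ are Fuchsian with the same orientation. If $g$ is the genus, the Toledo invariant for this orientation is therefore
\[
\sum_i\mathrm{rk}(e_i)\,(2g-2)=\mathrm{rk}(J\otimes\R)\,(2g-2).
\]
This is the maximal value. The case of $\SP_{2n}(\Z)$ is obtained by taking for $J$ the symmetric $n\times n$ matrices over $\Q$.

(2) The center of $\bG$ has odd order, so the principal homomorphism $\SL_2\to\bG$ factors through $\PGL_2$. Apply Lemma \ref{lem:twist} with an indefinite quaternion division algebra. The resulting homomorphism is still principal over $\R$. Hence the flexible group given by Lemma \ref{lem:fuchsian} is Hitchin.
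\end{proof}

\begin{thebibliography}{GKNW26}

\bibitem[ADLM25]{ADLM} J. Audibert, S. Douba, G.-S. Lee, and L. Marquis. Zariski-closures of linear reflection groups. Preprint, 2025.

\bibitem[Aud22]{Aud1} J. Audibert. Zariski-dense surface groups in non-uniform lattices of split real Lie groups. arXiv:2206.01123, 2022.

\bibitem[Aud25]{Aud2} J. Audibert. Maximal representations in lattices of the symplectic group. \emph{Geom. Dedicata} 219 (2025), Paper 21.

\bibitem[AZ23]{AZ} J. Audibert and M. Zshornack. Rational approximation for Hitchin representations. Preprint, 2023.

\bibitem[BC08]{BC} M. Baker and D. Cooper. A combination theorem for convex hyperbolic manifolds, with applications to surfaces in 3-manifolds. \emph{J. Topol.} 1 (2008).

\bibitem[BIW10]{BIW} M. Burger, A. Iozzi, and A. Wienhard. Surface group representations with maximal Toledo invariant. \emph{Ann. of Math.} 172 (2010).

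\bibitem[BL20]{BL} S. Ballas and D. D. Long. Constructing thin subgroups of $\SL(n+1,\R)$ via bending. \emph{Algebr. Geom. Topol.} 20 (2020).

\bibitem[BPS19]{BPS} J. Bochi, R. Potrie, and A. Sambarino. Anosov representations and dominated splittings. \emph{J. Eur. Math. Soc.} 21 (2019).

\bibitem[BT65]{BT} A. Borel and J. Tits. Groupes r\'eductifs. \emph{Publ. Math. IH\'ES} 27 (1965).

\bibitem[FG06]{FG} V. Fock and A. Goncharov. Moduli spaces of local systems and higher Teichm\"uller theory. \emph{Publ. Math. IH\'ES} 103 (2006).

\bibitem[GKNW26]{GKNW} Z. Greenberg, D. Kaufman, M. Niemeyer, and A. Wienhard. Noncommutative cluster varieties and moduli spaces of local systems. arXiv preprint, August 2026.

\bibitem[Ham15]{Ham} U. Hamenst\"adt. Incompressible surfaces in rank one locally symmetric spaces. \emph{Geom. Funct. Anal.} 25 (2015).

\bibitem[Hit92]{Hit} N. Hitchin. Lie groups and Teichm\"uller space. \emph{Topology} 31 (1992).

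\bibitem[Jac68]{Jac} N. Jacobson. \emph{Structure and Representations of Jordan Algebras}. Amer. Math. Soc., 1968.

\bibitem[JM87]{JM} D. Johnson and J. Millson. Deformation spaces associated to compact hyperbolic manifolds. In \emph{Discrete Groups in Geometry and Analysis}. Birkh\"auser, 1987.

\bibitem[KLM24]{KLM} J. Kahn, F. Labourie, and S. Mozes. Surface groups in uniform lattices of some semi-simple groups. \emph{Acta Math.} 232 (2024).

\bibitem[KLP17]{KLP} M. Kapovich, B. Leeb, and J. Porti. Anosov subgroups: dynamical and geometric characterizations. \emph{Eur. J. Math.} 3 (2017).

\bibitem[KM12]{KM} J. Kahn and V. Markovi\'c. Immersing almost geodesic surfaces in a closed hyperbolic three manifold. \emph{Ann. of Math.} 175 (2012).

\bibitem[KMRT98]{KMRT} M.-A. Knus, A. Merkurjev, M. Rost, and J.-P. Tignol. \emph{The Book of Involutions}. Amer. Math. Soc., 1998.

\bibitem[KW21]{KW} J. Kahn and A. Wright. Nearly Fuchsian surface subgroups of finite covolume Kleinian groups. \emph{Duke Math. J.} 170 (2021).

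\bibitem[LRT11]{LRT} D. D. Long, A. W. Reid, and M. Thistlethwaite. Zariski dense surface subgroups in $\SL(3,\Z)$. \emph{Geom. Topol.} 15 (2011).

\bibitem[LT18]{LT1} D. D. Long and M. Thistlethwaite. Zariski dense surface subgroups in $\SL(4,\Z)$. \emph{Exp. Math.} 27 (2018).

\bibitem[LT24]{LT2} D. D. Long and M. Thistlethwaite. Zariski dense surface groups in $\SL(2k+1,\Z)$. \emph{Geom. Topol.} 28 (2024).

\bibitem[Mar91]{Mar} G. A. Margulis. \emph{Discrete Subgroups of Semisimple Lie Groups}. Springer, 1991.

\bibitem[PR94]{PR} V. Platonov and A. Rapinchuk. \emph{Algebraic Groups and Number Theory}. Academic Press, 1994.

\bibitem[Sar14]{Sar} P. Sarnak. Notes on thin matrix groups. In \emph{Thin Groups and Superstrong Approximation}. Cambridge Univ. Press, 2014.

\bibitem[Sco78]{Sco} P. Scott. Subgroups of surface groups are almost geometric. \emph{J. London Math. Soc.} 17 (1978); correction, 32 (1985).

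\bibitem[Thu97]{Thu} W. P. Thurston. \emph{Three-Dimensional Geometry and Topology, Vol. 1}. Princeton Univ. Press, 1997.

\end{thebibliography}

\end{document}
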